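\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\miso}{m_{\mathrm{iso}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Uniqueness of large isoperimetric surfaces]{Uniqueness of large isoperimetric surfaces without decay assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
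Let $(M,g)$ be a Riemannian manifold of dimension $n\geq3$ whose metric tends to the Euclidean metric at infinity, at no particular rate. We assume that the curvature is bounded, that the scalar curvature is non-negative outside a compact set, and that the isoperimetric mass is positive and finite. We prove that the isoperimetric problem has exactly one solution for all large volumes outside a set of finite logarithmic measure. The boundaries of these solutions are disjoint spheres that fill the end up to a set of finite logarithmic measure. Examples show that the size of the exceptional set of volumes is optimal. This extends results of M.~Eichmair and J.~Metzger, and their later generalizations, all of which require a definite rate of decay.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the uniqueness of large isoperimetric regions in manifolds whose metric tends to the Euclidean metric at infinity. We call such manifolds asymptotically Euclidean. No rate of convergence is assumed, and the derivatives of the metric are not required to decay.

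G.~Huisken and S.-T.~Yau \cite{HY} and R.~Ye \cite{Ye} found that an end which is asymptotic to Schwarzschild of positive mass carries a canonical foliation by stable constant mean curvature spheres. H.~Bray \cite{Br} conjectured that the leaves are isoperimetric. M.~Eichmair and J.~Metzger proved this in \cite{EM1} for $n=3$ and in \cite{EM2} for all $n$. They show that large isoperimetric regions exist and are close to centered coordinate balls. Uniqueness then follows from the local uniqueness of the leaves.

The Schwarzschild asymptotics have since been replaced by decay of the metric and two of its derivatives at a rate $\tau>(n-2)/2$. For $n=3$ this is due to O.~Chodosh, M.~Eichmair, Y.~Shi, and H.~Yu \cite{CESY} and to H.~Yu \cite{Yu1}. The case $n\geq4$ was settled recently by H.~Yu \cite{Yu2}, who obtains uniqueness when three derivatives decay and the scalar curvature satisfies $R=o(|x|^{-n})$. In each of these works, uniqueness is inherited from the canonical foliation, as constructed by C.~Nerz \cite{Ne} and by M.~Eichmair and T.~Koerber \cite{EK}.

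The isoperimetric problem does not involve derivatives of the metric. Neither does the isoperimetric mass $\miso$ of G.~Huisken \cite{Hu}, which equals the ADM mass in the situations above \cite{JL,CESY,Yu2}. This mass has been studied in dimension three under $C^0$ asymptotics in \cite{BFM,AFNP,BF}. Under such asymptotics no canonical foliation is available. Our main result is that the isoperimetric surfaces nevertheless form one, up to a small exceptional set. We write $\rho(V)$ for the radius of a Euclidean ball of volume $V$. The other terms are defined in Section \ref{sec:def}.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be asymptotically Euclidean of dimension $n\geq3$. Assume that the curvature is bounded, that the negative part of the scalar curvature is integrable, and that $0<\miso<\infty$. There exist $V_0>0$ and an open set $\CB\subset(0,\infty)$ with
\[
\int_{\CB}\frac{dV}{V}<\infty
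\]
such that the following hold.
\begin{enumerate}[(i)]
\item For every $V\geq V_0$ there is an isoperimetric region of volume $V$. Every such region is bounded by a smooth embedded sphere on which $|x|=(1+o(1))\rho(V)$.
\item If $V\geq V_0$ and $V\notin\CB$, this region is unique. Its boundary is disjoint from the boundary of every other isoperimetric region of volume at least $V_0$.
\item The points of the end that lie on none of the surfaces in (ii) form a set of finite measure with respect to $|x|^{-n}dx$.
\end{enumerate}
\end{theorem}

We deduce Theorem \ref{thm:main} from the next result, whose hypotheses can be checked in a given chart.

\begin{theorem}\label{thm:energy}
Let $(M,g)$ be asymptotically Euclidean, with $\del g\in L^2\cap L^\infty$ and $R\in L^1\cap L^\infty$ on the end and with ADM mass $m>0$. Then $\miso=m$ and the conclusions of Theorem \ref{thm:main} hold. Moreover, for all large $V$,
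\begin{equation}\label{eq:size}
\int_{\CB\cap[V,\infty)}\frac{dV'}{V'}\leq\frac{C(n)}{m}\int_{\{|x|>\rho(V)/2\}}\big(|R|+|\del g|^2\big)\,dx .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:all}
Assume in addition that $|R|+|\del g|^2=o(|x|^{-n})$. Then the isoperimetric region is unique for every large volume. The boundaries of these regions are disjoint and cover the complement of a compact set.
\end{corollary}

The corollary contains the uniqueness assertions of \cite[Corollary 1.2]{EM1} and \cite[Theorem 1.4]{Yu2}. One would like to take $\CB=\emptyset$ in general. This is impossible, even if $R\geq0$ and the curvature decays as in Schwarzschild.

\begin{theorem}\label{thm:sharp}
Let $\mathcal Z\subset[2,\infty)$ be closed with $\int_{\mathcal Z}dV/V<\infty$. There is a metric on $\R^n$ with $R\geq0$ and $|\Rm|=O(|x|^{-n})$ that satisfies the hypotheses of Theorems \ref{thm:main} and \ref{thm:energy} and has infinitely many isoperimetric regions of volume $V$ for every large $V\in\mathcal Z$.
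\end{theorem}

We do not know whether the curvature bound in Theorem \ref{thm:main} can be dropped. We also point out that the existence and centering statement \cite[Theorem 1.1]{EM1} makes no integrability assumption on the scalar curvature, so it is not formally a special case of (i).

The main step is Proposition \ref{prop:key}. It says that two large isoperimetric surfaces at distance $d$ from each other are almost parallel, unless the measure $(|R|+|\del g|^2)\,dx$ concentrates near them at a scale no smaller than $d$. A covering argument shows that such concentration is rare. To pass to Theorem \ref{thm:main}, we use the Ricci flow to construct a chart in which $\del g\in L^2$.

Several ideas come from earlier work. Effective volume comparison as a means of centering is from \cite{EM1}. Section \ref{sec:comparison} adapts to integral bounds the argument of \cite{Yu2}, which combines the inequality of N.~Fusco and V.~Julin \cite{FJ} with a change of gauge. For decaying metrics, the convexity of area under translations that we use in Section \ref{sec:key} is computed in \cite{EK}. The passage from isoperimetry to entropy to curvature in Section \ref{sec:flow} follows G.~Perelman's proof of pseudolocality \cite{Pe}. The Ricci flow has been used to study mass by Y.~Li \cite{Li} and P.~Burkhardt-Guim \cite{BG}, among others.

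\subsection*{Structure of this paper}
Section \ref{sec:def} fixes notation. Sections \ref{sec:comparison} to \ref{sec:center} show that large isoperimetric regions exist and are centered graphs under the hypotheses of Theorem \ref{thm:energy}. In Section \ref{sec:key} we compare two such regions, and in Section \ref{sec:cover} we prove Theorem \ref{thm:energy} and Corollary \ref{cor:all}. Theorem \ref{thm:main} is proved in Section \ref{sec:flow}. Appendix \ref{sec:LS} contains a logarithmic Sobolev inequality, and Appendix \ref{sec:examples} the proof of Theorem \ref{thm:sharp}.

\section{Definitions and notation}\label{sec:def}

Throughout, $n\geq3$ and $\omega$ is the area of $\Sp$. We let $\rho=\rho(V)=(nV/\omega)^{1/n}$ and $I(V)=\omega\rho^{n-1}$.

\begin{definition}
A smooth, connected, complete Riemannian manifold $(M,g)$, possibly with compact boundary, is asymptotically Euclidean if the complement of a compact set has a chart $x$ onto $\{|x|>1/2\}\subset\R^n$ in which $g_{ij}\to\delta_{ij}$ as $|x|\to\infty$. The chart has finite energy if $\del g\in L^2\cap L^\infty$ and $R\in L^1\cap L^\infty$ on $\{|x|\geq1\}$.
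\end{definition}

The inner radius of a chart can be normalized by scaling. As in \cite{EM1}, we fill in $\del M$ by a compact manifold and extend the metric, which gives $\hat M\supset M$. For $r\geq1$, we let $B_r\subset\hat M$ be the bounded region enclosed by $\{|x|=r\}$. Euclidean balls are written $B(a,r)$. For $\Omega\subset\hat M$, we denote the perimeter by $P_g(\Omega)$ and the volume of $\Omega\cap M$ by $|\Omega|_g$. We set
\[
D_g(\Omega)=P_g(\Omega)-I(|\Omega|_g).
\]
The same symbols without subscript refer to the Euclidean metric. Sets that agree almost everywhere are identified. A set of finite volume and perimeter is admissible if it contains $\hat M\setminus M$.

\begin{definition}
Let $A(V)$ be the infimum of $P_g$ over the admissible sets of volume $V$. A minimizer is called an isoperimetric region. The isoperimetric mass is
\[
\miso=\limsup_{V\to\infty}\frac{2\,(I(V)-A(V))}{(n-1)\,\omega\,\rho(V)} .
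\]
\end{definition}

Adding or removing a fixed region $B_r$ changes volume by a bounded amount and raises perimeter by at most a bounded amount. It follows that $A(V)=(1+o(1))I(V)$, and that $\miso$ agrees with Huisken's definition by exhaustions. There is $\gamma\in(0,1)$ such that all subsets of $\hat M$ of finite volume satisfy
\begin{equation}\label{eq:crude}
P_g(\Omega)\geq\gamma I(|\Omega|_g);
\end{equation}
see \cite[Lemma 2.4]{EM1}, whose proof applies here.

\emph{From now until the end of Section \ref{sec:cover} we assume that the chart has finite energy.} We extend $g$ from $\{|x|\geq1\}$ to a smooth metric on $\R^n$, also called $g$. Let
\[
k^{ij}=(\det g)\,g^{ij}-\delta^{ij},\qquad U^j=\del_ik^{ij},\qquad\sigma=-\del_jU^j .
\]
If $\nu$ is the Euclidean outer normal of $E\subset\R^n$, then $P_g(E)=\int_{\del^*E}\Psi(x,\nu)$ and $|E|_g=\int_EJ$, where
\begin{equation}\label{eq:PsiJ}
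\Psi(x,N)=\sqrt{|N|^2+k_x(N,N)},\qquad J=\det(\delta+k)^{\frac1{2n-2}}=1+\frac{\tr k}{2(n-1)}+O(|k|^2).
\end{equation}
Comparing the terms of second order, we see that
\begin{equation}\label{eq:LL}
\sigma=(\det g)R+O(|\del g|^2).
\end{equation}
This form of the scalar curvature goes back to \cite{LL}. Thus $\sigma\in L^1\cap L^\infty$, and
\[
\mu=(|\sigma|+|\del k|^2)\,dx
\]
is a finite measure. We define the ADM mass $m$ by
\[
2(n-1)\,\omega\,m=\fm:=\int_{\R^n}\sigma .
\]
Since $-U^j=\del_ig_{ij}-\del_jg_{ii}+O(|k||\del k|)$, this is the usual flux integral under the usual decay assumptions. By the Sobolev inequality, $k\in L^{2^*}$ with $2^*=2n/(n-2)$.

We say that a family of sets $E\subset\R^n$ has \emph{uniform area growth} if $P(E;B(z,r))\leq Cr^{n-1}$ for all $z$ and $r$, with one constant $C$.

\begin{lemma}\label{lem:trace}
Let $f\in L^{2^*}(\R^n)$ be smooth with $\del f\in L^2$. For sets $E$ of uniform area growth,
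\begin{equation}\label{eq:trace1}
\int_{\del^*E\cap\bar B(z,r)}|f|\leq Cr^{n/2}\big(\|\del f\|_{L^2(B(z,2r))}+\|f\|_{L^{2^*}(B(z,2r))}\big).
\end{equation}
As $r\to\infty$, uniformly in $z$ and $E$,
\begin{equation}\label{eq:trace2}
\int_{B(z,r)}f^2=o(r^2),\qquad\int_{\del^*E\cap B(z,r)}f^2=o(r).
\end{equation}
\end{lemma}

\begin{proof}
By the trace inequality of N.~Meyers and W.~Ziemer \cite{MZ}, $\int_{\del^*E}|u|\leq C\int_{\R^n}|\del u|$ for Lipschitz functions $u$ of compact support. We apply this to $f$ times a cut-off function and use H\"older's inequality to obtain \eqref{eq:trace1}. The first part of \eqref{eq:trace2} follows from H\"older's inequality outside a large fixed ball. The second follows from the first and from the trace inequality for $f^2$ times a cut-off function.
\end{proof}

\section{Effective volume comparison for metrics of finite energy}\label{sec:comparison}

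Let $E\subset\R^n$ have finite perimeter and volume, and let $\rho=\rho(|E|)$. By \cite[Theorem 1.1]{FJ} there is $a\in\R^n$ with
\begin{equation}\label{eq:FJ}
\rho^{-n-1}|E\Delta B(a,\rho)|^2+\int_{\del^*E}\Big|\nu-\frac{x-a}{|x-a|}\Big|^2\leq C(n)D(E).
\end{equation}

\begin{proposition}[Cf. \cite{Yu2}]\label{prop:comparison}
Consider a sequence of sets $E$ of uniform area growth with $\rho\to\infty$, diameter $O(\rho)$, and $D(E)=o(\rho^{n-1})$. With $a$ as in \eqref{eq:FJ},
\[
D_g(E)=(1+o(1))D(E)-\frac{\fm\rho}{4}\Big(1-\frac{|a|^2}{\rho^2}\Big)_++o(\rho).
\]
\end{proposition}

\begin{proof}
Let $\Sigma=\del^*E$, $B=B(a,\rho)$, and $Z=(x-a)/\rho$. Since $E$ meets $B$, the field $Z$ is bounded on $E$. We first check that
\begin{equation}\label{eq:Z}
\int_\Sigma|\nu-Z|^2\leq CD(E).
\end{equation}
Scale so that $\rho=1$ and let $r=|x-a|$. The divergence theorem gives
\[
\frac12\int_\Sigma|\nu-\nabla r|^2=P(E)-\int_E\frac{n-1}r=D(E)+(n-1)\int_{E\Delta B}\frac{|r-1|}r .
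\]
The flux of $(r-1)^2\nabla r$ through $\del B$ vanishes. Hence
\[
\int_\Sigma(r-1)^2\leq C\int_{E\Delta B}\frac{|r-1|}{r}+C\int_\Sigma|\nu-\nabla r|^2 ,
\]
and \eqref{eq:Z} follows from \eqref{eq:FJ}.

Let $G=\nabla\Delta^{-1}\sigma$ and $W^{ij}=\Delta^{-1}(\del_iU^j-\del_jU^i)$. The tensor $W$ is smooth and antisymmetric. It is obtained from $k$ by Riesz transforms, so Lemma \ref{lem:trace} applies to it. Also, $\del_i(k^{ij}-W^{ij})=-G^j$. Using \eqref{eq:trace2} and \eqref{eq:Z}, we find that, up to an error $o(\rho+D(E))$,
\[
\int_\Sigma k(\nu,\nu)=\int_\Sigma(k-W)^{ij}\nu_i\nu_j=\int_\Sigma(k-W)^{ij}\nu_iZ_j=\int_E\Big(\frac{\tr k}\rho-G\cdot Z\Big).
\]
Since $|G|\leq C|x|^{1-n}*|\sigma|$, we have $\int_{E\Delta B}|G|\leq C|E\Delta B|^{1/n}=o(\rho)$. Moreover,
\[
\int_BG\cdot Z=\frac\rho2\int_B(1-|Z|^2)\,\sigma=\frac{\fm\rho}2\Big(1-\frac{|a|^2}{\rho^2}\Big)_++o(\rho).
\]
Finally, \eqref{eq:PsiJ} and \eqref{eq:trace2} give
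\[
P_g(E)=P(E)+\frac12\int_\Sigma k(\nu,\nu)+o(\rho),\qquad I(|E|_g)=I(|E|)+\frac1{2\rho}\int_E\tr k+o(\rho).\qedhere
\]
\end{proof}

\section{Density estimates and minimizing sequences}\label{sec:existence}

We begin by estimating the cost of a change of volume.

\begin{lemma}\label{lem:fix}
There are $c>0$ and a function $\epsilon(V)\to0$ such that, if $V$ is large and $|V'-V|=r^n\leq cV$, then
\begin{equation}\label{eq:fix}
|A(V')-A(V)|\leq Cr^{n-1}\Big((r/\rho)^{\frac1{n+1}}+\min\{r,\epsilon(V)r^{1-\frac n2}\}\Big)\leq\frac\gamma2I(r^n).
\end{equation}
\end{lemma}

\begin{proof}
Let $v=r^n$, and let $\Omega$ be admissible of volume $V$ with $P_g(\Omega)\leq2I(V)$. Let $\ell^{n+1}=c_1v\rho$, and consider the connected family of balls $B\subset\{|x|>\rho/4\}$ of radius $\ell$. If $c$ is small depending on $c_1$, then $\ell<\rho/8$ and $|B|_g>2v$.

Suppose that $|B\setminus\Omega|_g\geq v$ for all of these balls. The Poincar\'e inequality $|B\cap\Omega|\,|B\setminus\Omega|\leq C\ell^{n+1}P(\Omega;B)$ gives $|B\cap\Omega|\leq Cc_1\rho P(\Omega;B)$. Integrating over the centers, we obtain $|\Omega\setminus B_{\rho/2}|\leq Cc_1\rho^n$, which is false for small $c_1$. Thus $|B\setminus\Omega|_g<v<|B\cap\Omega|_g$ for some $B$. Moving this ball to infinity, we find $B_+$ and $B_-$ with $|B_+\setminus\Omega|_g=v=|B_-\cap\Omega|_g$.

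Let $f$ be the Euclidean distance to the center of $B_+$, and let $\xi=\ell^{-1}f\,\nabla^gf/|\nabla^gf|_g$. In $B_+$ we have $|\xi|_g\leq1$ and $|\dv_g\xi|\leq C(\ell^{-1}+|\del g|)$. On $\del B_+$, $\xi$ is the unit normal. Therefore
\[
P_g(\Omega\cup B_+)-P_g(\Omega)\leq P_g(B_+)-P_g(B_+\cap\Omega)\leq\int_{B_+\setminus\Omega}\dv_g\xi\,dV_g .
\]
The right side is at most $Cv/\ell+C\min\{v,\|\del g\|_{L^2(\{|x|>\rho/4\})}\sqrt v\}$. The same bound holds for $P_g(\Omega\setminus B_-)-P_g(\Omega)\leq P_g(B_-)-P_g(B_-\setminus\Omega)$. Exchanging the roles of $V$ and $V'$ proves the first inequality. The second holds once $c$ is small and $V$ is large.
\end{proof}

\begin{lemma}\label{lem:density}
Large isoperimetric regions $\Omega$ satisfy $P_g(\Omega;B_r)\leq Cr^{n-1}$ for $r\geq1$, and the sets $\Omega\setminus B_1$ have uniform area growth. If $z$ is in the support $\del\Omega$ of the perimeter measure, $r\leq c\rho$, and $B(z,r)\subset\{|x|>1\}$, then
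\[
|B(z,r)\cap\Omega|\geq cr^n,\qquad|B(z,r)\setminus\Omega|\geq cr^n,\qquad P(\Omega;B(z,r))\geq cr^{n-1}.
\]
\end{lemma}

\begin{proof}
For $r\leq c\rho$, the upper bounds follow from \eqref{eq:fix} by comparison with the union of $\Omega$ and the ball. For larger $r$ they follow from $A(V)\leq2I(V)$. Let $v(r)=|B(z,r)\cap\Omega|_g$. By \eqref{eq:crude} and \eqref{eq:fix}, for almost every $r$,
\[
\gamma I(v)\leq P_g(\Omega)-P_g(\Omega\setminus B(z,r))+Cv'\leq\tfrac\gamma2I(v)+Cv' .
\]
Hence $v\geq cr^n$. The complement is treated in the same way. The last bound follows from the relative isoperimetric inequality.
\end{proof}

\begin{lemma}\label{lem:exist}
If $V$ is large and $A(V)<I(V)$, there is an isoperimetric region of volume $V$.
\end{lemma}

\begin{proof}
A minimizing sequence subconverges locally to an admissible set $\Omega$ of volume $V_1\leq V$. Let $V_2=V-V_1$. As in \cite{RR}, we cut along slowly diverging coordinate spheres on which the trace tends to zero, and apply the Euclidean isoperimetric inequality to the outer parts. This gives
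\[
A(V)\geq P_g(\Omega)+I(V_2)\geq A(V_1)+I(V_2).
\]
Thus $\gamma I(V_1)<I(V)-I(V_2)\leq I(V)V_1/V$, so that $V_1\geq\gamma^nV$. Since $A/I\to1$ and $I$ is strictly concave, $V_2=o(V)$. Now \eqref{eq:fix} gives $I(V_2)\leq\frac\gamma2I(V_2)$. Hence $V_2=0$.
\end{proof}

\section{Large isoperimetric surfaces are centered graphs}\label{sec:center}

\begin{theorem}\label{thm:center}
If $m\leq0$, then $\miso\leq0$. If $m>0$, then $\miso=m$ and there are isoperimetric regions of every large volume. The boundary of each of them is a smooth graph
\[
\Sigma=\{a+se^{v(\theta)}\theta:\theta\in\Sp\},
\]
where $v$ is orthogonal to the affine functions and, as $V\to\infty$,
\begin{equation}\label{eq:graph}
s=(1+o(1))\rho,\qquad a=o(\rho),\qquad\|v\|_{C^1}=o(1),\qquad\|v\|^2_{H^1}=o(\rho^{2-n}).
\end{equation}
On balls of fixed radius, $\Sigma$ is a graph with uniform $W^{2,p}$ bounds for every $p<\infty$.
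\end{theorem}

\begin{proof}
(a) Proposition \ref{prop:comparison}, applied to centered balls, gives
\begin{equation}\label{eq:upper}
A(V)\leq I(V)-\tfrac14\fm\rho+o(\rho).
\end{equation}

(b) Consider a sequence of isoperimetric regions $\Omega$ with $V\to\infty$. By Lemma \ref{lem:density}, $D(\Omega\setminus B_1)=o(\rho^{n-1})$. So $\Omega\setminus B_1$ differs from a ball $B(a',\rho)$ by a set of volume $o(\rho^n)$. By the density estimates, every point of $\del\Omega$ is within distance $o(\rho)$ of $\del B(a',\rho)$ or of $B_1$.

If $|a'|\leq3\rho$, let $E=\Omega\setminus B_1$. Otherwise, let $E=\Omega\setminus B_\rho$. In the second case we discard a separate piece of volume $v=o(V)$, whose perimeter is at least $\gamma I(v)\geq I(V)-I(V-v)$. In both cases $D_g(E)\leq D_g(\Omega)+O(1)$, and Proposition \ref{prop:comparison} gives
\begin{equation}\label{eq:lower}
A(V)-I(V)\geq\tfrac12D(E)-\tfrac14\fm\rho\,(1-|a|^2/\rho^2)_+-o(\rho).
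\end{equation}
If $m\leq0$, this and Lemma \ref{lem:exist} show that $\miso\leq0$. If $m>0$, existence follows from \eqref{eq:upper} and Lemma \ref{lem:exist}. Comparing \eqref{eq:upper} with \eqref{eq:lower}, we then find $\miso=m$, $a=o(\rho)$, and $D(E)=o(\rho)$.

In particular, $a'=o(\rho)$. The cavity $B_{\rho/2}\setminus\Omega$ has volume $v=o(V)$, and filling it saves perimeter at least $\gamma I(v)$. By \eqref{eq:fix}, $v=0$. Thus $|x|=(1+o(1))\rho$ on $\del\Omega$.

(c) For $z\in\del\Omega$ and $r\leq c\rho$, let $F$ minimize Euclidean perimeter among the sets that agree with $\Omega$ outside $\bar B=\bar B(z,r)$. These sets have uniform area growth, by comparison with $F\setminus(\bar B\cap B')$ for balls $B'$. Let $\psi(r)=r^{1-n}(P(\Omega;\bar B)-P(F;\bar B))$. By \eqref{eq:fix} and by \eqref{eq:trace1} for $k$,
\begin{equation}\label{eq:dev}
\psi(r)\leq C(r/\rho)^{\frac1{n+1}}+o(1)\,r^{1-\frac n2}.
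\end{equation}
Let $\mathbf e(r)=\min_{|w|=1}r^{1-n}\int_{\del^*\Omega\cap B(z,r)}|\nu-w|^2$. We use De Giorgi's lemma in the form due to I.~Tamanini \cite{Ta}: there are dimensional constants $\epsilon_0$, $\vartheta\in(0,1)$, and $C$ such that $\mathbf e(r)\leq\epsilon_0$ implies $\mathbf e(\vartheta r)\leq\frac12\mathbf e(r)+C\psi(r)$.

Fix a small $\kappa>0$. By \eqref{eq:FJ}, $\mathbf e(\kappa\rho)\leq C\kappa^2+o(1)$, and the minimizing vector $w$ is within $C\kappa+o(1)$ of $z/|z|$. Iterating and using \eqref{eq:dev}, we obtain for every fixed $r_0>0$ that
\[
\sum_{j\geq0:\ \vartheta^j\kappa\rho\geq r_0}\mathbf e(\vartheta^j\kappa\rho)^{1/2}\leq C\kappa^{\frac1{2n+2}}+o(1).
\]
By the lower density bound, this sum controls the total change of the minimizing vectors. Since $\kappa$ is arbitrary, $\int_{\del^*\Omega\cap B(z,r_0)}|\nu-z/|z||^2\to0$, uniformly in $z$.

(d) By \eqref{eq:fix}, at scales $r\leq1$ the set $\Omega$ almost minimizes the Lipschitz elliptic integrand $\Psi$, with relative error $Cr^{1/(n+1)}$. Small excess therefore implies that $\del\Omega$ is locally a graph with uniform $C^{1,\alpha}$ bounds \cite{Bo,DS}. It follows that $\nu=x/|x|+o(1)$ on $\del\Omega$, so $\del\Omega$ is a radial graph. It is smooth and has constant mean curvature. Testing the equation with a cut-off function bounds this constant. The equation in non-divergence form then gives the $W^{2,p}$ bounds.

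Write $\del\Omega$ as a graph $se^v$ about the center $a$, with $\int v=0$. For small $a/\rho$ we have $\int v\,\theta\,d\theta=-\frac\omega na/\rho+O(|a|^2/\rho^2)+o(1)$. By degree theory this vector vanishes for some $a=o(\rho)$. On functions orthogonal to the affine ones,
\begin{equation}\label{eq:Q}
Q(v):=\int_{\Sp}\big(|\nabla v|^2-(n-1)v^2\big)\geq c\|v\|_{H^1}^2 .
\end{equation}
By Taylor expansion, as in \cite{Fu}, the Euclidean deficit of the region enclosed by the graph is $(\frac12+o(1))s^{n-1}Q(v)$. It is $o(\rho)$ by (b). This gives the last estimate in \eqref{eq:graph}.
\end{proof}

\section{Isoperimetric surfaces cross only where energy concentrates}\label{sec:key}

Assume that $m>0$. For each large isoperimetric region, fix $(a,s,v)$ as in Theorem \ref{thm:center}. For two such regions, let
\[
d=d(\Omega_1,\Omega_2)=|a_1-a_2|+|s_1-s_2|+s_1\|v_1-v_2\|_{L^\infty}.
\]
Along each ray from the origin the two boundaries are at most $C(n)d$ apart. In particular, $|\rho_1-\rho_2|\leq C(n)d$.

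Let $N_t(\Omega)$ be the Euclidean $t$-neighborhood of $\del\Omega$. Given $\eta>0$, we define the \emph{concentration scale}
\[
t(\Omega)=\max\{t\in[0,\rho/10]:\mu(N_t(\Omega))\geq\eta\,\fm\,t/\rho\}.
\]
Since $\mu$ is finite, $t(\Omega)=o(\rho)$.

\begin{proposition}\label{prop:key}
There are $\eta=\eta(n)>0$ and $V_0>0$ with the following property. Let $\Omega_1$ and $\Omega_2$ be isoperimetric regions whose volumes, not necessarily equal, are at least $V_0$. If $d=d(\Omega_1,\Omega_2)>t(\Omega_1)$, then one region contains the other, and the Euclidean distance between their boundaries is at least $d/2$.
\end{proposition}

We have no control of $\del^2k$, except through $\sigma$. The following identities show that this suffices. On a hypersurface with normal $\nu$, the operators $T_{il}=\nu_i\del_l-\nu_l\del_i$ are tangential, and $\int T_{il}f=0$ if the hypersurface is closed. By inspection,
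\begin{equation}\label{eq:T}
\begin{split}
\nu_j\del_rU^j&=T_{jr}U^j-\nu_r\sigma,\\
\nu_i\nu_j\del_l\del_rk^{ij}&=\nu_jT_{il}(\del_rk^{ij})+\nu_lT_{jr}U^j-\nu_l\nu_r\sigma .
\end{split}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:key}]
It is enough to verify the conclusion along a subsequence of any sequence of such pairs whose volumes diverge. If $d/s_1$ stays away from zero, the conclusion follows from \eqref{eq:graph}. So we assume that $d=o(s_1)$. In steps (a) to (f) all constants depend only on $n$, and $\eta$ is fixed.

\medskip\noindent
(a) \emph{Rescaling.} We use $(x-a_1)/s_1$ as the new coordinate and scale the metric accordingly. The quantities $k$, $\sigma$, $\mu$, $\fm$, $d$, $a_i$, $s_i$ now refer to the new metric. Thus $a_1=0$, $s_1=1$, $d=o(1)$, and $\fm$ is comparable to $\rho_1^{2-n}$. Let
\[
\eps^2=\eta\,\fm .
\]
By hypothesis, $\mu(N_t(\Omega_1))\leq2\eps^2t$ for $d\leq t\leq1/20$. By \eqref{eq:trace2} and \eqref{eq:graph}, the following quantities are $o(\eps^2)$: the integral of $|k|^2+|J-1|^2$ over $B(0,2)$, its integral over any of the graphs below, and $\|v_i\|^2_{H^1}$. Since the original $\sigma$ is integrable, $\int\min\{|x|,1\}|\sigma|=o(\eps^2)$ as well.

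The surface $\del\Omega_1$ need not have small curvature in $L^2$, so we smooth it at scale $d$. Let $\bar v=(1-d^2\Delta)^{-1}v_1$, where $\Delta$ is the Laplacian of $\Sp$. Since $\bar v$ is an average of the heat flow of $v_1$, we have $\|\bar v\|_{C^1}=o(1)$, $\|\bar v-v_1\|_{L^\infty}=o(d)$, and $\|\bar v\|_{H^1}\leq\eps$. Let
\[
b=\|\Delta\bar v\|_{L^2},\qquad\phi_i=v_i-\bar v .
\]
Then $\|\bar v\|_{H^2}\leq Cb$ and $\phi_1=-d^2\Delta\bar v$.

Let $\bar\Sigma=\del\bar E$ be the surface $z=e^{\bar v(\theta)}\theta$, and let $\nu$ be its normal. We identify functions on $\bar\Sigma$, on its images $a+s\bar\Sigma$, and on $\Sp$. For
\[
|a|\leq3d,\qquad|s-1|\leq3d,\qquad|\phi|\leq2d,\qquad|\nabla\phi|=o(1),
\]
let $E$ be the region bounded by the surface $a+se^\phi z$, and set
\[
p(a,s,\phi)=s^{1-n}P_g(E),\qquad q(a,s,\phi)=s^{-n}|E|_g .
\]
The parameters $(a_i,s_i,\phi_i)$ correspond to $\Omega_i$. Finally, let
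\[
e(a,s)=\eps^2+\int_{a+s\bar\Sigma}\big(|\sigma|+|\del k|^2\big).
\]
Call a segment in $(a,s)$-space \emph{steep} if $|\dot a|\leq|\dot s|/2$. Along a steep segment the surfaces $a+s\bar\Sigma$ move monotonically, with normal speed comparable to $|\dot s|$. Hence, along every steep segment within distance $Cd$ of $(0,1)$,
\begin{equation}\label{eq:steep}
\int e\leq C\eps^2d,\qquad\int\sqrt e\leq C\eps d .
\end{equation}
Any two of our parameters $(a,s)$ are joined by two steep segments through $(0,1+10d)$. By \eqref{eq:steep} we can fix $s_0\in[1,1+d]$ with $e(0,s_0)\leq C\eps^2$.

\medskip\noindent
(b) \emph{The variation of the mean curvature.} Extend $\nu$ to be homogeneous of degree zero. Consider the vector field $\xi(z)=\Psi_N(a+sz,\nu(z))$, where the subscript denotes the gradient in $N$. Let $H(a,s)$ be the restriction of $\dv\xi$ to $\bar\Sigma$. Explicitly,
\begin{equation}\label{eq:H}
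H(a,s)=\Psi_{N_iN_j}\del_i\nu_j+s\,\frac{U\cdot\nu}{\Psi}-s\,\frac{\xi^l\,\del_lk(\nu,\nu)}{2\Psi^2}.
\end{equation}
The function $H_0=e^{n\bar v}H(0,s_0)$ satisfies
\begin{equation}\label{eq:H0}
\|H_0-(n-1)+\Delta\bar v\|_{L^2}\leq C\eps+o(1)\,b .
\end{equation}
Let $\dot H$ be the derivative of \eqref{eq:H} in a unit direction of $(a,s)$-space. Second derivatives of $k$ occur in $\dot H$ only in the combinations \eqref{eq:T}. The other terms are bounded by $C|\del k|(1+|\del k|+|\nabla^2\bar v|)$. Integrating by parts, we obtain for every Lipschitz function $\psi$ that
\begin{equation}\label{eq:Hdot}
\Big|\int\psi\,\dot H\,d\theta\Big|\leq C\sqrt e\,\|\psi\|_{H^1}+C(e+b\sqrt e)\,\|\psi\|_{L^\infty}.
\end{equation}

\medskip\noindent
(c) \emph{Expansion in $\phi$.} We have
\[
p(a,s,\phi)=\int e^{(n-1)(\bar v+\phi)}\,\Psi(a+se^\phi z,\theta-\nabla\bar v-\nabla\phi)\,d\theta .
\]
Expand $\Psi$ in its second argument about $\theta-\nabla\bar v$. The terms of order zero and one add up to the flux of $\xi$ through the surface $e^\phi z$. The remainder is $(\frac12+o(1))\int|\nabla\phi|^2$. Since $(\dv\xi)(e^tz)=e^{-t}H(a,se^t)$, the divergence theorem gives
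\[
p(a,s,\phi)-p(a,s,0)=\int e^{n\bar v}\int_0^\phi e^{(n-1)t}H(a,se^t)\,dt\,d\theta+\big(\tfrac12+o(1)\big)\int|\nabla\phi|^2 .
\]
Replacing $H(a,se^t)$ by $H(a,s)$ changes the first term by
\[
\int_{-2d}^{2d}\int\psi_t\,\frac{d}{dt}H(a,se^t)\,d\theta\,dt,\qquad\psi_t=\frac{e^{n\bar v}}{n-1}\Big(\operatorname{sgn}(t)\big(e^{(n-1)\phi}-e^{(n-1)t}\big)\Big)_+ .
\]
Here $\|\psi_t\|_{H^1}\leq C\|\phi\|_{H^1}$ and $|\psi_t|\leq Cd$. We then replace $H(a,s)$ by $H(0,s_0)$ along steep segments. Both errors are controlled by \eqref{eq:Hdot} and \eqref{eq:steep}. Expanding the exponential and using \eqref{eq:H0}, we conclude that
\begin{equation}\label{eq:p}
\begin{split}
p(a,s,\phi)={}&p(a,s,0)+\int H_0\phi+\frac12\int\big(|\nabla\phi|^2+(n-1)^2\phi^2\big)+o(\|\phi\|^2_{H^1})\\
&+O\big(\eps d\|\phi\|_{H^1}+bd\|\phi\|_{L^2}+\eps(\eps+b)d^2\big).
\end{split}
\end{equation}
Similarly, $q(a,s,\phi)-q(a,s,0)=\int e^{n\bar v}\int_0^\phi e^{nt}J(a+se^tz)\,dt\,d\theta$. By \eqref{eq:steep}, the $L^2$ norm of $\sup_{|t|\leq2d}|J(a+se^tz)-J(z)|$ is $O(\eps d)$. With $J_0=e^{n\bar v}J(z)$, we have $\|J_0-1\|_{L^2}\leq C\eps$ and
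\begin{equation}\label{eq:q}
q(a,s,\phi)=q(a,s,0)+\int J_0\phi+\big(\tfrac n2+o(1)\big)\int\phi^2+O(\eps d\|\phi\|_{L^2}).
\end{equation}

\medskip\noindent
(d) \emph{The smoothed surface is almost round.} Recall that $\int\phi_1=0$ and $\|\phi_1\|_{L^2}=d^2b\leq\eps$. By \eqref{eq:H0} and \eqref{eq:p},
\[
p(0,1,\phi_1)-p(0,1,0)\geq\tfrac12d^2b^2+\tfrac14\|\phi_1\|_{H^1}^2-C\eps^2d^2 .
\]
Choose the constant $c$ so that $q(0,1,c)=q(0,1,\phi_1)$. Then $|c|\leq d$, and \eqref{eq:q} gives $|c|\leq C\eps d^2b$. By \eqref{eq:p},
\[
p(0,1,c)-p(0,1,0)\leq C\eps d^2(\eps+b+b^2).
\]
Since $\Omega_1$ is isoperimetric, $p(0,1,\phi_1)\leq p(0,1,c)$. As $\eps=o(1)$, it follows that
\begin{equation}\label{eq:b}
b\leq C\eps,\qquad\|\phi_1\|_{H^1}\leq C\eps d .
\end{equation}
In particular, $\|\nu-z\|_{H^1}\leq C\eps$.

\medskip\noindent
(e) \emph{Translations and dilations.} In this step $\phi=0$. We write $\del_X$ for the derivative in the direction $(\beta,\lambda)$ of $(a,s)$-space, where $X=\beta+\lambda z$ and $|\beta|,|\lambda|\leq1$. We write $\del_\alpha$ for the derivative in a unit direction $(\alpha,0)$, and $\equiv$ for equality up to $O(e)$. We claim that $f=p-(n-1)q$ satisfies
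\begin{equation}\label{eq:hess}
\del_X\del_\alpha f\equiv\tfrac12\,\fm\;\alpha\cdot\beta .
\end{equation}
Using $z$ as the coordinate, it suffices to compute at $(a,s)=(0,1)$. This introduces a factor $1+o(1)$, which is harmless because $o(\fm)=o(\eps^2)$.

We have $p=\int_{\bar\Sigma}\Psi(a+sz,\nu)$. Differentiating twice and using \eqref{eq:T}, we find
\[
2\,\del_X\del_\alpha p\equiv-\int_{\bar\Sigma}\Big(T_{il}(X^l\nu_j)\,\del_\alpha k^{ij}+\alpha^rT_{jr}(X\cdot\nu)\,U^j\Big).
\]
By \eqref{eq:b} we may interchange $\nu$ and $z$ freely here. Hence
\begin{align*}
2\,\del_X\del_\alpha p\equiv\int_{\bar\Sigma}\Big(&(X\cdot\nu)\,\del_\alpha\tr k-(\alpha\cdot\beta)\,U\cdot\nu-n\lambda\,\del_\alpha k(\nu,z)\\
&-\del_\alpha k(\nu,\beta)+(\alpha\cdot\nu)\,U\cdot\beta\Big).
\end{align*}
The second line equals $-\alpha^lT_{il}(k^{ij}\beta_j)$ and integrates to zero. Next, $-\int_{\bar\Sigma}U\cdot\nu=\int_{\bar E}\sigma\equiv\fm$. From $\int_{\bar\Sigma}\alpha^lT_{il}(k^{ij}z_j)=0$ we obtain
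\[
\int_{\bar\Sigma}\big(\del_\alpha k(\nu,z)-(\alpha\cdot\nu)\tr k\big)\equiv\int_{\bar\Sigma}\big((\alpha\cdot z)\,U\cdot\nu-k(\nu,\alpha)\big)=-\int_{\bar E}(\alpha\cdot z)\,\sigma\equiv0 .
\]
On the other hand, $q=\int_{\bar E}J(a+sz)\,dz$, so that
\begin{align*}
\del_X\del_\alpha q&=\int_{\bar\Sigma}\big((X\cdot\nu)\,\del_\alpha J-n\lambda(\alpha\cdot\nu)(J-1)\big)\\
&\equiv\frac1{2(n-1)}\int_{\bar\Sigma}\big((X\cdot\nu)\,\del_\alpha\tr k-n\lambda(\alpha\cdot\nu)\tr k\big).
\end{align*}
These formulas combine to give \eqref{eq:hess}.

The same integrations by parts show that all second derivatives of $p$ and $q$ in $(a,s)$ are $O(\sqrt e+e)$. The first derivatives at $(0,s_0)$ are $O(\eps)$. Integrating along steep segments, we see that
\begin{equation}\label{eq:grad}
\text{the gradients of $p$ and $q$ in $(a,s)$ are $O(\eps)$ and have oscillation $O(\eps d)$.}
\end{equation}
In the same way, \eqref{eq:hess} shows that $\nabla_af-\frac12\fm a$ has oscillation $O(\eps^2d)$. Thus, for a fixed vector $w_0$,
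\begin{equation}\label{eq:f}
f(a,s,0)=f(0,s,0)+w_0\cdot a+\tfrac14\fm|a|^2+O(\eps^2d^2).
\end{equation}

\medskip\noindent
(f) \emph{Comparison with the midpoint.} Let $\Phi=\|\phi_1\|_{H^1}+\|\phi_2\|_{H^1}=o(1)$. Consider the four parameters
\[
\zeta_i=(a_i,s_i,\phi_i),\qquad\zeta_i'=\big(\tfrac12(a_1+a_2),\,s_i',\,\tfrac12(\phi_1+\phi_2)\big),\qquad i=1,2,
\]
where $|s_i'-s_i|\leq d$. By \eqref{eq:p}, \eqref{eq:q}, \eqref{eq:b}, and \eqref{eq:grad}, the values of $p$ and $q$ at these parameters are within $O(\eps d+\Phi^2)$ of
\[
p(0,1,0)=\omega+O(\eps)\qquad\text{and}\qquad q(0,1,0)=\omega/n+O(\eps).
\]
The variation of $q$ is also $o(d)$. So we can choose $s_i'$ such that $\zeta_i'$ and $\zeta_i$ enclose the same volume, and then $s_i'-s_i=O(\eps d+\Phi^2)$.

For a function $F$ of the parameters, let $[F]=F(\zeta_1)+F(\zeta_2)-F(\zeta_1')-F(\zeta_2')$. This expression vanishes for affine functions of $(a,\phi)$. Consequently, $[p]$ and $[q]$ are $O(\eps d^2+\Phi^2+\eps|[s]|)$. The volume constraints give $n[\log s]+[\log q]=0$, and $[\log s]=[s]+O(\eps d^2+\Phi^2)$. We conclude that
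\[
|[s]|+|[p]|+|[q]|\leq C(\eps d^2+\Phi^2).
\]
Both $\Omega_i$ are isoperimetric. Therefore
\[
0\geq[\log(s^{n-1}p)]=[\log p]-\frac{n-1}n[\log q]=\frac{[f]}\omega+O(\eps^2d^2)+o(\Phi^2).
\]
By \eqref{eq:grad} and the bounds for $[s]$ and $s_i'-s_i$, the term $f(0,s,0)$ in \eqref{eq:f} contributes $O(\eps^2d^2)+o(\Phi^2)$ to $[f]$. Inserting \eqref{eq:p}, \eqref{eq:q}, and \eqref{eq:f}, we arrive at
\[
\tfrac18\fm|a_2|^2+\tfrac14Q(v_1-v_2)\leq C\eps^2d^2+C\eps d\,\Phi+o(\Phi^2).
\]
By \eqref{eq:b}, $\Phi\leq C\eps d+\|v_1-v_2\|_{H^1}$. In view of \eqref{eq:Q},
\begin{equation}\label{eq:final}
|a_2|\leq C\sqrt\eta\,d,\qquad\|v_1-v_2\|_{H^1}\leq C\eps d .
\end{equation}
We fix $\eta$ so that $C\sqrt\eta\leq1/10$.

\medskip\noindent
(g) \emph{A uniform estimate.} We claim that $\|v_1-v_2\|_{L^\infty}=o(d)$. Fix $\theta_0\in\Sp$, which we take to be the last coordinate direction, and return for a moment to the original scale. Over a disk of fixed radius, the two surfaces are graphs of functions $u_1$ and $u_2$ with slope $o(1)$ and uniformly bounded second derivatives in $L^{n}$. Let $w=u_2-u_1$ and $\hat d=\rho_1d$. At the point below the point of $\del\Omega_1$ with parameter $\theta$,
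\begin{equation}\label{eq:gap}
w/\rho_1=a_2\cdot\theta_0+s_2-1+(v_2-v_1)(\theta)+o(d).
\end{equation}
In particular, $|w|\leq C\hat d$. With $N=(-Du_i,1)$ and the constant mean curvatures $H_i$, the graphs satisfy
\[
\Psi_{x_n}+\sum_{j<n}\frac{d}{dx_j}\Psi_{N_j}=H_iJ .
\]
We subtract these equations by integrating the derivative along $u_t=u_1+tw$. The only coefficient that contains $\del^2k$ is $\Psi_{x_nx_n}$. By \eqref{eq:T}, and because $\del k$ and $\sigma$ are bounded, it is the divergence of a bounded field plus a term $O(1+|D^2u_t|)$. Hence
\[
\dv(\mathsf A\,Dw+\mathsf b_1w)+\mathsf b_2\cdot Dw+\mathsf c\,w=(H_1-H_2)J,
\]
where $\mathsf A$ is uniformly elliptic, $\mathsf b_1$ and $\mathsf b_2$ are bounded, and $\mathsf c$ is bounded in $L^n$. Testing with $\chi^2w$ and with $\chi^2$ for a cut-off function $\chi$ shows that $|H_1-H_2|\leq C\hat d$. The De Giorgi--Nash estimate \cite[Theorem 8.24]{GT}, with $\mathsf c\,w$ moved to the right side, bounds a H\"older norm of $w$ by $C\hat d$.

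Suppose that $|(v_2-v_1)(\theta_0)|\geq\kappa d$ along a subsequence, for some $\kappa>0$. By the H\"older bound and \eqref{eq:gap}, $|v_2-v_1|\geq\kappa d/2$ on a cap of radius $c/\rho_1$. Let $\ell=4(n-1)/(2n-5)$, so that $H^1(\Sp)\subset L^\ell$. Then \eqref{eq:final} gives
\[
c\,d\,\rho_1^{\frac54-\frac n2}\leq\|v_2-v_1\|_{L^\ell}\leq C\eps d\leq Cd\,\rho_1^{1-\frac n2},
\]
which is false for large $\rho_1$. This proves the claim.

We now have $|s_2-1|\geq(\frac9{10}-o(1))d$. By \eqref{eq:gap}, the gap between the rescaled surfaces has the sign of $s_2-1$ everywhere and is at least $(\frac8{10}-o(1))d$ in size. The proposition follows.
\end{proof}

\section{Uniqueness for most volumes}\label{sec:cover}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Theorem \ref{thm:center} gives (i) and $\miso=m$. For each $V\geq V_0$, choose an isoperimetric region $\Omega_V$ and let $t_V=t(\Omega_V)$. If $t_V=0$, then Proposition \ref{prop:key} applies to $\Omega_V$ and any other isoperimetric region of volume at least $V_0$. The two regions are strictly nested, so their volumes differ. Thus (ii) holds for such $V$.

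If $t_V>0$, let $L_V$ be the open interval of radius $Kt_V/\rho$ about $\log\rho$, where $K=K(n)$ is large. Suppose that $V<V'$ and that $L_V$ and $L_{V'}$ are disjoint. We claim that $N_{t_V}(\Omega_V)$ and $N_{t_{V'}}(\Omega_{V'})$ are disjoint. This is clear if $\rho'\geq2\rho$. Otherwise $\rho'-\rho\geq\frac K2(t_V+t_{V'})$. Then $d(\Omega_V,\Omega_{V'})>2(t_V+t_{V'})$ by the choice of $K$, and the claim follows from Proposition \ref{prop:key}.

By Vitali's lemma, there are countably many disjoint intervals $L_{V_j}$ whose fivefold enlargements cover all the $L_V$. Let $\CB$ be the set of volumes for which $\log\rho$ lies in one of these enlargements. By the definition of $t_V$ and the claim,
\[
\int_\CB\frac{dV}V\leq10nK\sum_j\frac{t_{V_j}}{\rho_j}\leq\frac{10nK}{\eta\,\fm}\sum_j\mu\big(N_{t_{V_j}}(\Omega_{V_j})\big)\leq\frac{10nK}{\eta\,\fm}\,\mu(\R^n).
\]
The neighborhoods that contribute to $\CB\cap[V,\infty)$ lie in $\{|x|>\rho(V)/2\}$, because $t_V=o(\rho)$. With \eqref{eq:LL}, this gives \eqref{eq:size}.

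Fix a ray from the origin, and let $r(V)$ be the radius at which it meets $\del\Omega_V$. Let $V<V'$ belong to the closed set $[V_0,\infty)\setminus\CB$. The two boundaries are at least $d/2$ apart, so $d\leq C(\rho'-\rho)$. Hence $0<r(V')-r(V)\leq C(\rho'-\rho)$. It follows that $\log r$ is an increasing, unbounded, Lipschitz function of $\log V$ on this set. Extend it linearly across $\CB$. Beyond a fixed radius, the points of the ray that are missed lie in the image of $\CB$. This image has measure at most $C\int_\CB dV/V$ with respect to $dr/r$. Integration over the rays gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
By \eqref{eq:LL}, $\mu(N_t(\Omega))=o(t/\rho)$, uniformly for $0<t\leq\rho/10$. So $t_V=0$ for all large $V$, and the preceding proof applies with $\CB=\emptyset$.
\end{proof}

\section{Finite isoperimetric mass implies finite energy}\label{sec:flow}

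\begin{theorem}\label{thm:chart}
Let $(M,g)$ be asymptotically Euclidean with bounded curvature. If the negative part $R^-$ of the scalar curvature is integrable and $\miso<\infty$, then $(M,g)$ has a chart of finite energy.
\end{theorem}

\begin{proof}
(a) \emph{The flow.} We rescale and replace a compact part of $M$ by a ball. In this way we may assume that $g$ is a metric on $\R^n$ that is as close to $\delta$ in $C^0$ as we wish. The hypotheses are preserved.

By \cite{SSS} (see also \cite{KL}), there is a smooth Ricci--DeTurck flow $\hat g_t$, $t\geq0$, with $\hat g_0=g$ and the following properties. For each $j$, the quantity $t^{j/2}\sup|\del^j(\hat g_t-\delta)|$ is bounded and tends to zero as $t\to\infty$. For $j\leq3$ it is at most a small constant $\epsilon=\epsilon(n)$ of our choice. Pulling back by diffeomorphisms gives a complete Ricci flow $g_t$ with $g_0=g$ and
\[
t|\Rm|+t^{3/2}|\nabla\Rm|\leq C(n)\epsilon .
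\]
A complete Ricci flow with $|\Rm|\leq C/t$ and bounded initial curvature has bounded curvature \cite[Theorem 3.1]{Ch}. In the gauge $\hat g_t$, the standard interior parabolic estimates hold uniformly at scale $\sqrt t$.

\medskip\noindent
(b) \emph{The scalar curvature controls the Ricci tensor.} A related estimate appears in \cite{Wa}. Let $\Box=\del_t-\Delta$. Recall that $\Box R=2|\Ric|^2$ and
\begin{align*}
\Box|\Ric|^2&\leq-2|\nabla\Ric|^2+C|\Rm||\Ric|^2,\\
\Box|\nabla\Ric|^2&\leq C|\Rm||\nabla\Ric|^2+C|\nabla\Rm||\Ric||\nabla\Ric| .
\end{align*}
For small $\epsilon$, it follows that $t|\Ric|^2+\frac12t^2|\nabla\Ric|^2-R$ is a subsolution of $\Box$. Let $w$ be the bounded solution of $\Box w=0$ with initial value $R^-$. By the maximum principle, the subsolution is at most $w$. Thus $S=R+2w$ satisfies
\begin{equation}\label{eq:S}
\Box S=2|\Ric|^2,\qquad|R|\leq S,\qquad t|\Ric|^2+\tfrac12t^2|\nabla\Ric|^2\leq S .
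\end{equation}
We have $\frac d{dt}\int w=-\int Rw\leq\min\{C\epsilon/t,\sup w\}\int w$. Hence $\int w\leq C(1+t)^{C\epsilon}$, and the mean value inequality shows that $\sup w$ is integrable in time. Using the differential inequality once more, we obtain
\begin{equation}\label{eq:w}
\int w\,dV_{g_t}\leq C,\qquad w\leq Ct^{-n/2}.
\end{equation}

\medskip\noindent
(c) \emph{An entropy bound.} Let $K=(4\pi\tau)^{-n/2}e^{-f}$ be the conjugate heat kernel with pole at $(x,t)$, where $t\geq2$ and $\tau=t-s$ at time $s$. Let
\[
\mathcal W(s)=\int\big(\tau(|\nabla f|^2+R)+f-n\big)K\,dV_{g_s}.
\]
Perelman's formula \cite{Pe} states that $\mathcal W'=2\tau\int|\Ric+\nabla^2f-\frac g{2\tau}|^2K$ and $\mathcal W(t-)=0$. It holds for complete flows with bounded geometry \cite{CTY,HN}.

We have $\miso<\infty$, and $g_s=(1+O(s))g$ for small $s>0$. So $g_s$ satisfies the hypothesis of Lemma \ref{lem:LS} with $\zeta(r)=\min\{\delta_n,Cr^{2-n}+Cs\}$. Also, $\int RK\geq-\int wK=-w(x,t)$. Therefore $\mathcal W(s)\geq-C(t^{1-n/2}+s)$. Letting $s\to0$, we find
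\begin{equation}\label{eq:entropy}
\int_0^t\tau\int\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2K\,dV_{g_s}\,ds\leq Ct^{1-n/2}.
\end{equation}

\medskip\noindent
(d) \emph{Curvature decay.} Fix a large time $t$ and let $\lambda=t^{-(n-2)/4}$. Rescale $\hat g$ parabolically so that this time becomes $1$. Given $x_0$, let $f_0,f_1,\dots,f_n$ correspond to poles at $x_0,x_0+e_1,\dots,x_0+e_n$ at time $2$, and let $u^j=2\tau(f_0-f_j)$.

As $t\to\infty$, the rescaled flows converge uniformly with all derivatives to the static Euclidean flow on $[1/4,2]$. Their kernels converge to Gaussians. So $du^j\to dx^j$ on $B(x_0,2)\times[1/2,1]$, uniformly in $x_0$. Subtracting the tensors in \eqref{eq:entropy} for two poles, we see that $\nabla^2u^j$ is $O(\lambda)$ in $L^2$ on this cylinder.

Let $\kappa$ be the supremum of $|\Rm|$ over $\R^n\times[1/4,1]$. By Shi's estimates, $|\nabla\Rm|\leq C\kappa$ on $[1/2,1]$. The Ricci identity expresses $\Rm(\cdot,\cdot)\nabla u^j$ as a combination of first derivatives of $\nabla^2u^j$. Multiply it by $\Rm(\cdot,\cdot)\nabla u^j$ and a cut-off function, integrate by parts, and sum over $j$. This gives
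\[
\int_{1/2}^1\int_{B(x_0,1)}|\Rm|^2\leq C\kappa\lambda .
\]
By the mean value inequality, $|\Rm|^2(x_0,1)\leq C\kappa\lambda$. In terms of $N(t)=t^{(n+2)/4}\sup|\Rm(g_t)|$, this says that $N(t)^2\leq C\sup_{[t/4,t]}N$ for all large $t$. Hence $N$ is bounded. By Shi's estimates,
\[
|\nabla^j\Rm|\leq C_j\,t^{-j/2}(1+t)^{-(n+2)/4}\qquad\text{for all }t>0 .
\]

These bounds are integrable at infinity. So the metrics $g_t$, $t\geq0$, are uniformly equivalent and converge smoothly to a complete flat metric $g_\infty$ on $\R^n$. We use Euclidean coordinates $y$ for $g_\infty$ from now on. Let $h_t=g_t-\delta$, and let $\Gamma_t$ denote the Christoffel symbols. Integrating $\del_tg=-2\Ric$ and $\del_t\Gamma=g^{-1}*\nabla\Ric$ from infinity, we find
\begin{equation}\label{eq:h}
|\del^jh_t|\leq Ct^{-j/2}(1+t)^{-(n-2)/4}\quad(j\leq2),\qquad|\del h_t|\leq C .
\end{equation}

\medskip\noindent
(e) \emph{The total scalar curvature is finite.} Let $T=\vartheta\rho^2\geq1$, with $\vartheta\in(0,1)$ to be chosen. Constants that may depend on $\vartheta$ are written $C_\vartheta$. Set
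\[
\Lambda=\sup_a\int_{B(a,\rho)}S(\cdot,T)\,dy<\infty .
\]
The weight $\chi=\exp(-\sqrt{1+|y-a|^2/\rho^2})$ satisfies $|\Delta\chi|\leq C\rho^{-1}t^{-1/2}\chi$ for $t\leq T$. We have
\[
\frac d{dt}\int S\chi\,dV_{g_t}=\int\big(2|\Ric|^2\chi-RS\chi+S\Delta\chi\big)\,dV_{g_t}.
\]
Since $\sup|R|$ is integrable in time, Gronwall's inequality gives
\begin{equation}\label{eq:Lambda}
\sup_{t\leq T}\int S\chi+\int_0^T\!\!\int|\Ric|^2\chi\leq C\Lambda .
\end{equation}
We combine this with \eqref{eq:S} and \eqref{eq:h} and integrate back from time $T$. For $t\leq T$, the norms in $L^2(B(a,2\rho))$ then satisfy
\begin{equation}\label{eq:norms}
\|\Ric\|\leq C\sqrt{\Lambda/t},\quad\|h_t\|\leq C_\vartheta\rho+C\sqrt{\Lambda T},\quad\|\Gamma_t\|\leq C_\vartheta+C\sqrt\Lambda\log(T/t).
\end{equation}

Choose $a$ with $\int_{B(a,\rho)}S(\cdot,T)\geq\Lambda/2$. For $r\in[\rho,2\rho]$, let $B=B(a,r)$, $Z=(y-a)/r$, and
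\[
F_t(r)=P_{g_t}(B)-P(B)-\frac{n-1}r\big(|B|_{g_t}-|B|\big).
\]
Let $\bar F_t$ be the mean of $F_t$ over $[\rho,2\rho]$. We estimate $\bar F_0$, $\bar F_T$, and their difference.

Since $\miso<\infty$, we have $D_g(B)\geq-C\rho$. Taylor expansion of $I$ gives
\begin{equation}\label{eq:F0}
\bar F_0\geq-C\rho-C\rho^{-1}\|h_0\|^2\geq-C_\vartheta\rho-C\vartheta\Lambda\rho .
\end{equation}

Form $k$ and $\sigma$ from $g_T$ as in Section \ref{sec:def}. By \eqref{eq:h}, $|k|^2\leq C_\vartheta\rho^{2-n}$ and $|\sigma-R|\leq C_\vartheta\rho^{-n}$. Up to an error $C_\vartheta\rho$, the quantity $F_T(r)$ equals
\[
\frac12\int_{\del B}k(\nu,\nu)-\frac1{2r}\int_B\tr k=-\frac1{4r}\int_B(r^2-|y-a|^2)\,\sigma .
\]
This identity, which is \cite[Proposition 2.1]{Yu2}, follows from two integrations by parts. Since $R=S-2w$, we conclude from \eqref{eq:w} that
\begin{equation}\label{eq:FT}
\bar F_T\leq-c\Lambda\rho+C_\vartheta\rho .
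\end{equation}

Let $\mathcal G=\Ric-\frac12Rg_t$, which is divergence free. With the normal $\nu_t$ and the measures of $g_t$,
\begin{align*}
\frac{d}{dt}F_t(r)&=\int_{\del B}\Big(\mathcal G(\nu_t,\nu_t)-\frac R2\Big)+\frac{n-1}r\int_BR\\
&=\int_{\del B}\Big(\mathcal G(\nu_t-Z,\nu_t)-\frac R2\Big)+\int_B\Big(\langle\mathcal G,\nabla Z\rangle+\frac{n-1}rR\Big).
\end{align*}
Here $|\nu_t-Z|\leq C|h_t|$ on $\del B$, and $\nabla Z=r^{-1}\operatorname{id}+O(|\Gamma_t|)$. Averaging in $r$ gives
\[
\Big|\frac d{dt}\bar F_t\Big|\leq C\Lambda/\rho+C\|\Ric\|\big(\|h_t\|/\rho+\|\Gamma_t\|\big).
\]
By \eqref{eq:norms}, $|\bar F_T-\bar F_0|\leq C\sqrt\vartheta\Lambda\rho+C_\vartheta\rho$. Together with \eqref{eq:F0} and \eqref{eq:FT}, this shows that $c\Lambda\leq C\sqrt\vartheta\Lambda+C_\vartheta$. We fix $\vartheta$ small. Then $\Lambda$ is bounded independently of $\rho$. Letting $\rho\to\infty$ in \eqref{eq:Lambda} with $a=0$, we obtain
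\[
R(g)\in L^1,\qquad\int_0^\infty\!\!\int_{\R^n}|\Ric|^2<\infty .
\]

\medskip\noindent
(f) \emph{The energy is finite.} Let $u_t$ be a component of $\Ric(g_t)$ in the coordinates $y$. Interior estimates for the linear equation satisfied by $\Ric$, together with \eqref{eq:h}, give $t^2\|\del^2u_t\|_{L^2}^2\leq Ct^{-1}\int_{t/2}^t\|\Ric\|^2_{L^2}$. For the spatial Fourier transform, the Cauchy--Schwarz inequality yields
\[
|\xi|^2\Big|\int_{t_1}^{t_2}\hat u_t(\xi)\,dt\Big|^2\leq\frac\pi2\int_0^\infty(1+t^2|\xi|^4)\,|\hat u_t(\xi)|^2\,dt .
\]
So $\del(h_{t_1}-h_{t_2})$ is bounded in $L^2$, and $h_{t_1}-h_{t_2}$ is bounded in $L^{2^*}$. Letting $t_1\to0$ and $t_2\to\infty$, we find $\del h_0\in L^2$ and $h_0\in L^{2^*}$. By \eqref{eq:h}, $h_0$ is Lipschitz, so it tends to zero at infinity. Thus $y$ restricts to a chart of finite energy on the end of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
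Let $y$ be the chart from Theorem \ref{thm:chart}. Since $\miso>0$, Theorem \ref{thm:center} shows that $m>0$. So Theorem \ref{thm:energy} applies in this chart. Both $|x|$ and $|y|$ are asymptotic to the distance from a fixed point, and both $dx$ and $dy$ are asymptotic to the volume element of $g$. The conclusions therefore hold in the chart $x$ as well.
\end{proof}

\appendix

\section{A logarithmic Sobolev inequality with a mass term}\label{sec:LS}

The proof below adapts the transport argument of D.~Cordero-Erausquin \cite{CE}. Let $G_\tau(z)=(4\pi\tau)^{-n/2}e^{-|z|^2/4\tau}$.

\begin{lemma}\label{lem:LS}
There is $\delta_n>0$ with the following property. Let $\zeta:(0,\infty)\to[0,\delta_n]$ be Lipschitz and non-increasing. Let $g$ be a complete metric on $\R^n$ such that $P_g(E)\geq(1-\zeta(r))\,\omega r^{n-1}$ for all bounded sets $E$, where $r=\rho(|E|_g)$. If $u\in H^1$ and $\int u^2=1$, then for every $\tau>0$,
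\[
4\tau\int|\nabla u|^2-\int u^2\log u^2-n-\frac n2\log(4\pi\tau)\geq-2n\int_{\R^n}\zeta(|z|/2)\,G_\tau(z)\,dz .
\]
\end{lemma}

\begin{proof}
Let $\beta=1-\zeta$, and let $v=v(r)$ be the Euclidean symmetric decreasing rearrangement of $|u|$. The co-area formula gives $\int|\nabla u|^2\geq\int\beta^2v'^2$. It suffices to prove the inequality for $v$, with this weighted energy. By approximation, we may take $v$ to be positive and Lipschitz, with $v^2$ a multiple of $G_\tau$ near infinity.

Define $T(r)$ by $\int_{B(0,r)}v^2=\int_{B(0,T(r))}G_\tau$. Then $v^2=G_\tau(T)\,T'(T/r)^{n-1}$. With $\varphi(t)=t-1-\log t\geq0$, we have
\[
\log\big(T'(T/r)^{n-1}\big)\leq\beta\big(T'+(n-1)T/r\big)-n-(n-1)\varphi(\beta T/r)+2n\zeta(r).
\]
If $T\geq2r$ and $\delta_n$ is small, the sum of the last two terms is negative. If $T<2r$, it is at most $2n\zeta(T/2)$. Since $\beta'\geq0$, integration by parts on $\R^n$ gives
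\[
\int v^2\beta\big(T'+(n-1)T/r\big)\leq-2\int\beta vv'T\leq4\tau\int\beta^2v'^2+\frac1{4\tau}\int T^2v^2 .
\]
To conclude, note that $\int T^2v^2=2n\tau$, that $\int v^2\log G_\tau(T)=-\frac n2\log(4\pi\tau)-\frac n2$, and that $\int v^2\zeta(T/2)=\int\zeta(|z|/2)G_\tau$.
\end{proof}

\section{The exceptional set cannot be made smaller}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose a smooth function $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$, equals $1$ on $\mathcal Z$, and satisfies $0<\int\chi\,dV/V<\infty$. For small $c>0$, let
\[
\mathsf m(V)=c\exp\Big(2\int_0^V\chi(t)\frac{dt}t\Big)-c .
\]
This function is bounded and non-decreasing, and $V\mathsf m'(V)$ is bounded. On $\mathcal Z$ we have $V\mathsf m'>2\mathsf m$. Consider the metric
\[
g=\frac{dr^2}{1-2\mathsf m\,r^{2-n}}+r^2g_{\Sp},\qquad\mathsf m=\mathsf m(V(r)),
\]
where $V(r)$ solves $V'=\omega r^{n-1}(1-2\mathsf m(V)r^{2-n})^{-1/2}$ with $V(0)=0$. For small $c$ this is a smooth metric on $\R^n$, and $V(r)$ is the volume of the centered ball of radius $r$. In the coordinates $x=r\theta$,
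\[
|g-\delta|+r|\del g|+r^2|\Rm|=O(r^{2-n}),\qquad R=2(n-1)\,r^{1-n}\frac{d\mathsf m}{dr}\geq0 .
\]
So the chart has finite energy, and $\miso=m=\mathsf m(\infty)>0$.

On the centered sphere of radius $r$, the first spherical harmonics are eigenfunctions of the stability operator with eigenvalue
\[
(n-1)\,r^{-n}\Big(n\,\mathsf m-r\frac{d\mathsf m}{dr}\Big).
\]
Since $r\,d\mathsf m/dr=(n+o(1))V\mathsf m'(V)$, this is negative for large $V\in\mathcal Z$. The centered ball of such a volume is therefore not isoperimetric. By Theorem \ref{thm:center}, there is an isoperimetric region of this volume, and its boundary is connected. It is not a centered ball, so it is not invariant under rotations. Its images under $SO(n)$ form an infinite family of isoperimetric regions.
\end{proof}

\end{document}
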